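# Stable Long-time Geometrization: Double-Cusp Necks on Closed 3-Manifolds Without Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The work of Fischer–Moncrief and M. Anderson suggests that an expanding vacuum spacetime can carry out the Thurston decomposition of its Cauchy surface. Anderson asked for a solution in which cusped hyperbolic manifolds move apart along thin torus necks. We prove that such solutions exist and are stable under all small perturbations. Let $M$ be a closed oriented 3-manifold glued from cusped hyperbolic pieces. Assume that at each gluing torus the two cusp shapes are at distance less than $\pi/\sqrt3$ in the hyperbolic plane, as happens for every double. Then a non-empty open set of vacuum data on $M$ has future complete developments whose normalized constant mean curvature slices converge to the hyperbolic pieces. The necks converge to double cusps, and the reduced volume tends to its topological lower bound. The proof combines a Liouville theorem for the linearized equations on the double cusp with Bel–Robinson estimates, in which compensated compactness reduces the error terms to the blueshift of null geodesics.

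## 1. Introduction

Consider an expanding vacuum spacetime foliated by closed hypersurfaces of constant mean curvature (CMC), and scale each leaf so that its mean curvature is 3. Fischer and Moncrief [8] showed that the volume of the scaled leaves, the reduced volume, is non-increasing. It is bounded below by $(-\sigma(M)/6)^{3/2}$, where $\sigma(M)\le0$ is the Yamabe invariant. By Perelman's work this bound is the volume of the hyperbolic part of $M$ [3, 12]. One would like to know whether the Einstein flow actually separates $M$ into its geometric pieces.

The general results in this direction are conditional. Anderson [1], Reiris [18] and Lott [15] assume that the flow exists for all time with scale-invariant curvature bounds. Mondal and Yau [17] assume that the reduced volume of a closed hyperbolic manifold approaches its infimum. The unconditional stability theorems concern manifolds with a single geometry: Andersson and Moncrief [4] treat closed hyperbolic manifolds, and Choquet-Bruhat and Moncrief [6] treat circle bundles with $U(1)$ symmetry.

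Anderson [2] posed the problem of finding a solution in which two cusped hyperbolic manifolds separate along a torus neck. Reiris [18] introduced explicit $\mathbb T^2$-symmetric solutions, the double cusps, as models for the neck, and glued them to hyperbolic pieces at the level of initial data. Bellati and Reiris [5] proved that a double cusp on $\mathbb R\times\mathbb T^2$ is stable under $\mathbb T^2$-symmetric perturbations with vanishing twist. They left open both non-symmetric perturbations and the joint evolution of the neck and the hyperbolic pieces.

Here we treat these two problems together. We obtain an open set of data whose flow realizes a non-trivial torus decomposition, with no symmetry and no assumption on the future of the solution. To our knowledge this is the first result of this kind.

The main new difficulty comes from waves that travel around the collapsing tori. They can be trapped at the center of a neck. The tori there grow more slowly than the Hubble length, so at the cosmological scale these waves are blueshifted without bound, and each additional derivative worsens the energy estimate. We therefore work with three derivatives of the metric and use the exact blueshift rate. The blueshift is the source of the condition on the cusp shapes. We do not treat larger mismatches or Seifert pieces, and we do not claim a pointwise curvature bound.

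The curvature estimates use the Bel–Robinson tensor, as in [7, 4], together with the compensated compactness theorem of Murat, Tartar and Gérard [19, 9]. For other uses of compensated compactness in relativity see [10]. Proving decay by contradiction, with high and low frequencies treated separately, is familiar from damped wave equations [14]. Combining modulation with a Liouville theorem is familiar from soliton theory [16]. The two wave equations with positive potentials in Section 5 come from [5].

## 2. Double cusps and the glued models

### 2.1. The evolution equations in CMC time.

Let $\mathbf n$ be the future unit normal of a CMC foliation, and label the leaves so that their mean curvature $\operatorname{div}\mathbf n$ is $3e^{-s}$. We write the spacetime metric and the second fundamental form as
$$\mathbf g=e^{2s}\big(-N^2ds^2+g_{ab}(dx^a+X^ads)(dx^b+X^bds)\big),\qquad K=e^s(g+\Sigma).\tag{2.1}$$
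A *state* is a smooth pair $(g,\Sigma)$ satisfying the constraints
$$\operatorname{tr}\Sigma=0,\qquad\operatorname{div}\Sigma=0,\qquad\operatorname{Scal}+6=|\Sigma|^2.\tag{2.2}$$
The electric and magnetic parts $\Psi=(E,B)$ of the spacetime curvature $\mathbf R$ are
$$E=\operatorname{Ric}+2g+\Sigma-\Sigma\circ\Sigma,\qquad B=\operatorname{curl}\Sigma,\tag{2.3}$$
where the curl is symmetrized. The remaining vacuum equations are
$$(\partial_s-\mathcal L_X)g=2(N-1)g+2N\Sigma,\tag{2.4}$$
$$(\partial_s-\mathcal L_X)\Sigma=-\Sigma-NE+\nabla^2N-(N-1)g+N\,\Sigma\circ\Sigma,\tag{2.5}$$
$$-\Delta N+(3+|\Sigma|^2)N=3.\tag{2.6}$$
The reduced volume is $\operatorname{Vol}(M,g)$. We denote the connection of $\mathbf g$ by $\mathbf D$, and we write $u\simeq v$ when $u/v$ lies between two positive constants.

### 2.2. The double cusps and their CMC foliation.

For $0\le\ell<\pi/\sqrt3$ put
$$\alpha=\frac32+\frac{\ell^2}{2\pi^2},\qquad q=1-\frac1\alpha=\frac{\pi^2+\ell^2}{3\pi^2+\ell^2}\in\Big[\frac13,\frac25\Big),\qquad\kappa=\frac2{1+q}>1.$$
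The double cusp [18, 5] is the vacuum metric
$$\mathbf g=e^{2a}(-dt^2+dx^2)+\boldsymbol\gamma,\qquad\boldsymbol\gamma=R\,(e^{2W}d\theta_1^2+e^{-2W}d\theta_2^2),$$
$$R=R_0e^{2t}\cosh2x,\qquad W=\frac\ell\pi\Big(\arctan e^{2x}-\frac\pi4\Big),\qquad a=\alpha t-\frac{\alpha q}2\log\cosh2x.$$
As $x\to\pm\infty$, the shapes of the tori tend to $\gamma_\pm=e^{\pm\ell/2}d\theta_1^2+e^{\mp\ell/2}d\theta_2^2$. These are at distance $\ell$ in the hyperbolic plane of marked flat tori, taken with curvature $-1$.

The CMC foliation was found in [18]. We need its asymptotics with a rate, so we include a proof.

**Proposition 2.1.** *There is a smooth, even, bounded function $f(x)$ such that the level sets of $s=a-f(x)$ are spacelike with mean curvature $3e^{-s}$. Their normal is $\mathbf n=e^{-a}(\cosh\phi\,\partial_t+\sinh\phi\,\partial_x)$ with $\phi(x)$ odd. As $x\to+\infty$, with all derivatives,*
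$$\tanh\phi=q+O(e^{-3x}),\qquad e^f/\cosh\phi=1+q+O(e^{-3x}).$$

*Proof.* The conditions to be satisfied are
$$f'=\alpha(\tanh\phi-q\tanh2x),\qquad\phi'=\frac{3e^f}{\cosh\phi}-(\alpha+2)-(3-\alpha)\tanh2x\tanh\phi.$$
We solve them on $x\ge0$ with $\phi(0)=0$ and extend by parity. All solutions are global, because $f'$ is bounded.

Let $\tanh\phi_*=q\tanh2x$. Then $f'$ has the sign of $\phi-\phi_*$. Where $\phi=\phi_*$ we have
$$(\phi-\phi_*)'=\frac{3e^f-H_*(x)}{\cosh\phi_*},$$
with $H_*$ between two positive constants. Choose $c_\pm$ with $3e^{c_-}<\inf H_*\le\sup H_*<3e^{c_+}$. The open regions $\{f>c_+,\ \phi>\phi_*\}$ and $\{f<c_-,\ \phi<\phi_*\}$ are forward invariant. The solutions with $f(0)=c_+$ and $f(0)=c_-$ enter the first and the second, respectively. By connectedness, some $f(0)\in(c_-,c_+)$ gives a solution that enters neither, and then $c_-\le f\le c_+$.

For this solution $\phi'\le-1$ whenever $|\phi|$ is large. So $\phi$ is bounded above. It is also bounded below, since otherwise $\phi\to-\infty$ and $f\to-\infty$.

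Any limit of translates of the solution is a bounded entire solution of the system with $\tanh2x$ replaced by 1. That system has the single equilibrium $\tanh\phi_\infty=q$, $e^{f_\infty}=(1+q)\cosh\phi_\infty$. Translate again and pass to a limit in which $f$ attains its supremum. At that point $\phi=\phi_\infty$ and $\phi'\le0$, so $\sup f\le f_\infty$. Likewise $\inf f\ge f_\infty$. Hence the solution converges to the equilibrium.

The linearization there is $(1+q)\begin{pmatrix}0&1\\3&-2\end{pmatrix}$, with eigenvalues $1+q$ and $-3(1+q)\le-4$. The non-autonomous terms are $O(e^{-4x})$. This gives the rate, and the equations give it for the derivatives. ∎

Define $r$ by $dr=e^fdx/\cosh\phi$ and $r(0)=0$. Then
$$|r|=(1+q)|x|+O(1),\qquad s=\alpha(t-q|x|)+O(1),\qquad R\simeq e^{2(1-q)s+2|r|}.\tag{2.7}$$
In the coordinates $(s,r,\theta)$ the double cusp has the form (2.1), with
$$g=dr^2+e^{-2qs}\gamma(r),\qquad N=\alpha^{-1}e^f\cosh\phi,\qquad X=-q\zeta\,\partial_r,\qquad\zeta=\frac{e^f\sinh\phi}{\alpha q}.$$
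The eigenvalues of $g+\Sigma$ along the tori are $e^{-f}(\cosh\phi+\sinh\phi\,(\tanh2x\pm W_x))$. For a suitable $R_0$, Proposition 2.1 therefore gives, as $r\to\pm\infty$ and with all derivatives,
$$e^{-2|r|}\gamma-\gamma_\pm,\quad\Sigma,\quad N-1,\quad\zeta\mp1\quad=\ O(e^{-\kappa|r|}).\tag{2.8}$$
The central torus $r=0$ is minimal in each leaf, because $R$ is even.

### 2.3. The glued models and their uniform properties.

Let $M$ be a closed, connected, oriented 3-manifold. Suppose it contains disjoint tori $\mathbb T_1,\dots,\mathbb T_n$, $n\ge1$, whose complement $\mathcal H$ carries a complete hyperbolic metric $g_{\mathcal H}$ of finite volume.

Truncate the cusps along disjoint horotori of one common area, and call what remains the *core*. The gluing maps may be taken affine. Then $\mathbb T_j=\mathbb R^2/\Lambda_j$ inherits two flat metrics of equal area. In suitable linear coordinates they are the metrics $\gamma_\pm$ above, for a unique $\ell=\ell_j\ge0$. We call $\ell_j$ the *mismatch* at $\mathbb T_j$. By Mostow–Prasad rigidity it depends only on the topology. We assume throughout that
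$$\ell_j<\pi/\sqrt3\qquad\text{for all }j.\tag{2.9}$$
We write $q_j,\kappa_j$ for the corresponding constants and $\mathbf q=(q_1,\dots,q_n)$.

For $b\in\mathbb R^n$ with large entries, attach the necks $[-b_j,b_j]\times\mathbb T_j$ to the core. Define the *model* $(g_b,\Sigma_b,N_b)$ as follows.

- On the core it is $(g_{\mathcal H},0,1)$.
- On $|r|\le b_j-1$ it is the leaf $s=b_j/q_j$ of the double cusp with $\ell=\ell_j$.
- On the *collars* $b_j-1\le|r|\le b_j$ we interpolate, with a fixed cutoff, to the exact cusp $(dr^2+e^{2(|r|-b_j)}\gamma_\pm,0,1)$. We keep $\Sigma_b$ trace-free, and we interpolate $\zeta$ to $\pm1$.

We identify all these manifolds with $M$ using the commuting vector fields equal to $\partial_{b_j}+\zeta\partial_r$ on the $j$-th neck and to $\partial_{b_j}$ elsewhere. From now on $\partial_{b_j}$ refers to this identification. Away from the collars,
$$\partial_{b_j}g_b=\mathcal L_{\zeta\partial_r}g_b-2e^{-2b_j}\gamma.$$

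Let $\omega=e^{-\kappa_j|r|}$ on the $j$-th neck and $\omega=0$ on the core. The following properties come from (2.8) and the inequality $\kappa_jq_j\ge1/2$.

**(M1)** The tensors $\Sigma_b$, $N_b-1$, $\operatorname{Ric}(g_b)+2g_b$ and $\partial_{b_j}(g_b,\Sigma_b,N_b)$ are $O(\omega)$ with all derivatives. The last is supported in the $j$-th neck. The $L^2$ norm of $\omega$ over that neck is $O(e^{-b_j})$.

**(M2)** If $b$ moves with velocity $\mathbf q$, the model solves (2.2) and (2.4)–(2.6) with $X=0$, except on the collars. If $|b_j-q_js|\le1$ for all $j$, then $\omega$ and the errors are $O(e^{-s/2})$ on the collars, with all derivatives.

Unless stated otherwise, norms and spatial derivatives refer to $g_b$, and $\|\cdot\|$ is the $L^2(M)$ norm. On a neck we take components in the orthonormal frame parallel to $\partial_r,\partial_{\theta_1},\partial_{\theta_2}$.

We will repeatedly *unwrap* a neck along a sequence with $b_j\to\infty$. This means lifting to its universal cover and using the coordinates $y=e^{-b_j}\theta$. In them $g_b$ is the fixed metric $dr^2+\gamma(r)$ away from the collars. If $u$ is bounded in $H^l(M)$, then $e^{-b_j}u$ is bounded in $H^l_{\rm loc}(\mathbb R^3)$. Its periods shrink to zero, so every weak limit $u_\infty$ is independent of $y$. Moreover,
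$$\|u_\infty\|_l^2:=\sum_{m\le l}\int_{\mathbb R}|\partial_r^mu_\infty|^2e^{2|r|}dr<\infty.$$
Rellich's theorem and the decay of $\omega$ give:

**(M3)** If the weak limit is zero on every neck, then $\|\omega\nabla^mu\|\to0$ for $m<l$.

**Lemma 2.2.** *The interior elliptic estimates hold on $(M,g_b)$ with constants independent of $b$, and so do the following.*

*(a) $\|u\|_{C^0}\le C(e^{\max b_j}\|u\|_{H^1}+\|u\|_{H^2})$. The average of a component of $u$ over the $j$-th central torus is bounded by $Ce^{b_j}\|u\|_{H^1}$.*

*(b) For vector fields, $\|Y\|_{H^1}\le C\|\mathbb LY\|$, where $\mathbb LY$ is the trace-free part of $\mathcal L_Yg_b$.*

*(c) For trace-free symmetric tensors,*
$$\|\nabla u\|^2=\|\operatorname{curl}u\|^2+\tfrac32\|\operatorname{div}u\|^2+3\|u\|^2+O(\|\omega u\|\,\|u\|).$$

*Proof.* Each piece of a neck of unit length has a finite cover of uniformly bounded geometry. Passing to the cover multiplies all integrals by the degree and preserves suprema. This gives the elliptic estimates.

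(a) Near $r=r_0$ the tori have diameter comparable to $d=e^{|r_0|-b_j}$. Let $\bar u$ be the torus average of $u$. The one-dimensional Sobolev inequality gives $|\bar u|\le Cd^{-1}\|u\|_{H^1}$. The difference $u-\bar u$ and its first derivatives have mean zero on each torus. The Poincaré inequality on the tori and the scaled Sobolev inequality on $|r-r_0|\le d$ then give $|u-\bar u|\le Cd^{1/2}\|u\|_{H^2}$.

(b) We have
$$\tfrac12\|\mathbb LY\|^2=\|\nabla Y\|^2+\tfrac13\|\operatorname{div}Y\|^2-\int\operatorname{Ric}(Y,Y).$$
Hence $\|Y\|_{H^1}\le C(\|\mathbb LY\|+\|\omega Y\|)$. If (b) failed as $\min b_j\to\infty$, unwrapping and (M3) would produce a non-zero, $y$-independent conformal Killing field of $dr^2+\gamma$ with $\|Y\|_1<\infty$. Such fields are constant combinations of $\partial_{y_1}$, $\partial_{y_2}$ and $R^{1/2}\partial_r$. None has finite norm.

(c) This is the Weitzenböck formula used by Koiso [13], combined with (M1). ∎

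The remaining sections are arranged as follows. Section 3 states the results, and Section 4 constructs initial data. Section 5 proves the Liouville theorem, and Section 6 derives the a priori estimates. Section 7 combines them.

## 3. Statements of the main results

### 3.1. The norms.

Given a state $(g,\Sigma)$ with lapse $N$ and a parameter $b$, we set
$$h=g-g_b,\qquad k=\Sigma-\Sigma_b,\qquad\nu=N-N_b,\qquad\mathcal M_l=\|h\|_{H^l}+\|k\|_{H^{l-1}}.$$
We also put $q_*=\max q_j$ and $\delta=\frac25-q_*$. Condition (2.9) says exactly that $\delta>0$. Note that $\delta\le\frac1{15}$.

### 3.2. Statements on stability and geometrization.

**Theorem 3.1 (Stability without symmetry).** *Assume (2.9). There are constants $s_*$ and $C$ with the following property. Let $s_0\ge s_*$, and take any state with $\mathcal M_3\le e^{-2s_0/5}$ relative to $b=s_0\mathbf q$.*

*Then the CMC flow starting from this state at $s_0$ exists for all $s\ge s_0$, and the spacetime is future causally geodesically complete. Moreover, there are a shift, a smooth curve $b(s)$ and a vector $b_\infty\in\mathbb R^n$ such that, relative to $b(s)$,*
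$$\mathcal M_2(s)\le Ce^{-2s/5},$$
$$\mathcal M_3(s)+\|h\|_{C^1}+\|k\|_{C^0}+\|\nu\|_{C^1}+|b(s)-s\mathbf q-b_\infty|\le Ce^{-\delta s}.$$

The pointwise bounds hold on all of $M$, including the collapsing necks. The next proposition shows that the hypothesis can be met.

**Proposition 3.2 (Initial data).** *For large $s_0$ there is a state with $\mathcal M_3\le Ce^{-s_0/2}$ relative to $b=s_0\mathbf q$.*

**Theorem 3.3 (Stable geometrization).** *Assume (2.9). There is a non-empty set of smooth vacuum initial data on $M$, open in the $C^\infty$ topology among all solutions of the constraints, whose maximal developments have the following properties.*

1. *They are future causally geodesically complete. The future of some Cauchy surface is foliated by CMC surfaces whose mean curvature $3e^{-s}$ tends to zero.*
2. *Modulo diffeomorphisms, $(g,\Sigma)(s)\to(g_{\mathcal H},0)$ in $H^3\times H^2$ on every compact subset of $\mathcal H$.*
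3. *The $j$-th neck approaches the double cusp with $\ell=\ell_j$ in $C^1\times C^0$. In the metric $g$ its length is $2q_js+O(1)$, and its central torus has area $\simeq e^{-2q_js}$, where $q_j=(\pi^2+\ell_j^2)/(3\pi^2+\ell_j^2)$.*
4. *The curvature satisfies $\|(E,B)\|_{H^1}\to0$, and*
$$\operatorname{Vol}(M,g(s))\longrightarrow\operatorname{Vol}(\mathcal H,g_{\mathcal H})=(-\sigma(M)/6)^{3/2}.$$

The double of any oriented cusped hyperbolic 3-manifold has all $\ell_j=0$. For examples with $\ell\ne0$, reglue the double of the figure-eight knot complement by $m$ meridional Dehn twists. The cusp shapes are $2\sqrt3\,i$ and $m+2\sqrt3\,i$. Thus $\cosh\ell=1+m^2/24$, and (2.9) holds for $|m|\le7$.

## 4. Proof of the existence of initial data

We use the conformal method, as in the gluing construction of [18].

*Proof of Proposition 3.2.* By Lemma 2.2 and (M2), the equation $\operatorname{div}\mathbb LY=-\operatorname{div}\Sigma_b$ has a solution with $\|Y\|_{H^l}\le C_le^{-s_0/2}$ for every $l$. Put
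$$\Sigma'=\Sigma_b+\mathbb LY,\qquad\mathsf r=\operatorname{Scal}(g_b)+6-|\Sigma'|^2.$$
By Lemma 2.2(a), $Y$ and $\mathsf r$ are $O(e^{-s_0/10})$ in every $C^l$. Also $\|\mathsf r\|_{H^l}\le C_le^{-s_0/2}$.

The pair $(u^4g_b,u^{-2}\Sigma')$ is a state when
$$8\Delta u=\mathsf r\,u+|\Sigma'|^2(u-u^{-7})+6(u^5-u).$$
The constants $1\mp\|\mathsf r\|_{C^0}$ are a subsolution and a supersolution. So there is a solution between them, and it is bounded in every $C^l$. It satisfies $(-8\Delta+V)(u-1)=-\mathsf r$, with $V\ge1$ bounded in every $C^l$. Hence $\|u-1\|_{H^3}\le Ce^{-s_0/2}$, and the estimate follows. ∎

## 5. Proof of a Liouville theorem for the double cusp

In this section we work on one double cusp, in the region $s<0$, and all fields are independent of $\theta$. Changing the size of the tori gives the linearized solution
$$\mathbf m=\mathcal L_{\zeta\partial_r}\mathbf g-2\boldsymbol\gamma.$$
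Its variations of $(g,\Sigma,N,X)$ are $(\partial_bg,\partial_b\Sigma,\partial_bN,0)$, with $\partial_b$ as in Section 2.3. We write $\operatorname{tr}_{\mathbb T}$ for the trace along the tori. Since the central torus is minimal and $\zeta(0)=0$,
$$\operatorname{tr}_{\mathbb T}\mathcal L_Yg=0,\qquad\operatorname{tr}_{\mathbb T}\partial_bg=-4\qquad\text{at }r=0,\tag{5.1}$$
for every $\theta$-independent vector field $Y$ on a leaf.

**Theorem 5.1.** *Let $h,k,\nu,X$ and $\lambda=\lambda(s)$ satisfy*
$$\|h\|_2+\|k\|_1+\|\nu\|_2+\|X\|_2+|\lambda|\le Ce^{(q-2/5)s}\qquad\text{for a.e. }s<0.$$
*Suppose that $(h+\lambda\partial_bg,\ k+\lambda\partial_b\Sigma,\ \nu+\lambda\partial_bN,\ X)$ solves, in distributions, the linearization of (2.2)–(2.6) at the double cusp. Suppose also that $\operatorname{div}h=0$ and $\operatorname{tr}_{\mathbb T}h|_{r=0}=0$. Then $h=0$ and $k=0$.*

*Proof.* In frame components the equations do not depend on $s$. We may therefore mollify in $s$, using only past values, and assume the same bounds for all $s$-derivatives.

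Let $\dot{\mathbf g}$ be the corresponding solution of the linearized vacuum equations. By (2.7), (2.8) and the Sobolev inequality, its frame components, their first derivatives, and all $t$-derivatives of these are $O(\rho)$, where
$$\rho=e^{3s/5}R^{-1/2}\simeq e^{(q-2/5)s-|r|}\simeq e^{3s/5-t-|x|}.$$
Write a general $\theta$-independent metric as
$$G+\boldsymbol\gamma_{IJ}(d\theta^I+\mathcal A^I)(d\theta^J+\mathcal A^J),$$
where $G$ and $\mathcal A^I$ live on the $(t,x)$-plane. We parametrize the torus metric as $R(e^{2W}d\theta_1^2+e^{-2W}(d\theta_2-P\,d\theta_1)^2)$. The background has $\mathcal A=0$ and $P=0$. Dots denote variations.

*Step 1: the twist.* The mixed Einstein equations say that the quantities
$$R\,\boldsymbol\gamma_{IJ}\,e^{-2a}(\partial_t\dot{\mathcal A}^J_x-\partial_x\dot{\mathcal A}^J_t)$$
are constant. The coefficients of $\dot{\mathcal A}$ and their first derivatives are $O(e^{8s/5}/R)$. So these constants are $O(Re^{-2s/5})$. This tends to zero along $x=0$ as $t\to-\infty$, and therefore $d\dot{\mathcal A}^I=0$.

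Since $8\alpha/5>2$, we may set $\Xi^I=\int_{-\infty}^t\dot{\mathcal A}^I_t\,dt$. Then $d\Xi^I=\dot{\mathcal A}^I$, and the field $\Xi=\Xi^I\partial_{\theta_I}$ satisfies
$$|\Xi|_g\le C\rho.\tag{5.2}$$
Subtracting $\mathcal L_\Xi\mathbf g$ removes $\dot{\mathcal A}$ and changes nothing else.

*Step 2: areal coordinates.* Put $x^\pm=t\pm x$ and $U_\pm=R_0e^{2x^\pm}$. When $\mathcal A=0$, the Einstein equations imply $\Box_GR=0$. Thus the null forms $\varpi_\pm=dR\pm*_GdR$ are closed. On the background they equal $dU_\pm$.

Their variations are closed and have coefficients $O(R\rho)$. Integrating from $t=-\infty$ gives functions $\dot U_\pm=O(R\rho)$ with $d\dot U_\pm=\dot\varpi_\pm$ and $\dot U_++\dot U_-=2\dot R$. Define
$$Z=Z^+\partial_++Z^-\partial_-,\qquad Z^\pm=\frac{\dot U_\pm}{2U_\pm}.$$
We claim that
$$|Z^\pm|+|\partial Z^\pm|\le Ce^{3s/5-x^\pm}.\tag{5.3}$$

By symmetry it suffices to treat $Z^-$. For $x\le0$ we have $U_-\simeq R$, which gives the bound on $Z^-$ there. Linearizing $G^{-1}(\varpi_-,\varpi_-)=0$ gives $|\partial_+Z^-|\le C\rho$ everywhere. Given a point with $x>0$, integrate along the past-directed ray $x^-=\text{const}$ until it meets $x=0$. On this ray $s$ decreases and $\rho\simeq e^{3s/5-x^+}$ with $x^+\ge x^-$. This gives the bound on $Z^-$ for $x>0$. The same argument applies to $\partial_tZ^-$. Together with the bound on $\partial_+Z^-$, this proves (5.3).

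*Step 3: the radiative variables.* The perturbation $\dot{\mathbf g}-\mathcal L_{Z+\Xi}\mathbf g$ changes neither $R$ nor the null forms $\varpi_\pm$. Hence its variation of $G$ has the form $2\dot a\,G$. Put
$$z_1=R^{1/2}(\dot W-ZW),\qquad z_2=R^{1/2}e^{-2W}\dot P.$$
As in [5], the linearized wave map equations for $(W,P)$ are
$$\Big(\partial_t^2-\partial_x^2+\frac1{\cosh^22x}\Big)z_1=0,\qquad\Big(\partial_t^2-\partial_x^2+\frac{1+4\ell^2/\pi^2}{\cosh^22x}\Big)z_2=0.$$
The derivatives of $W$ are $O(e^{-2|x|})$. So (5.3) and (2.7) give $|z_I|+|\partial z_I|\le Ce^{3s/5}\le Ce^{3\alpha t/5}$.

In the past light cone of any point with $s<0$, the energy of $z_I$ on $\{t=\text{const}\}$ is non-increasing in $t$. It tends to zero as $t\to-\infty$. The potentials are positive, so $z_1=z_2=0$.

The linearized constraints now read $\dot a_tR_t+\dot a_xR_x=0$ and $\dot a_xR_t+\dot a_tR_x=0$. Hence $\dot a$ is constant. Since $\mathcal L_{\partial_t}\mathbf g=2\alpha G+2\boldsymbol\gamma$, we conclude that
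$$\dot{\mathbf g}=\mathcal L_Y\mathbf g+c\,\mathbf m,\qquad Y=Z+\Xi+c_1\partial_t+c_2\,\zeta\partial_r,$$
with constants $c,c_1,c_2$.

*Step 4: the gauge conditions.* Fix a leaf, and let $u$ be the normal component of $Y$. Neither $\dot{\mathbf g}$ nor $\mathbf m$ changes the mean curvature, so $\Delta u=(3+|\Sigma|^2)u$. By (5.3) and (2.7),
$$u=O(e^{(1-q)|x|})=O(e^{|r|/2}).$$
For large $|r|$ the function $e^{3|r|/4}$ is a supersolution. Comparing with its small multiples shows that a positive supremum of $\pm u$ would be attained, which the equation forbids. Thus $Y$ is tangent to the leaves, and
$$h+\lambda\partial_bg=\mathcal L_Yg+c\,\partial_bg,\qquad k+\lambda\partial_b\Sigma=\mathcal L_Y\Sigma+c\,\partial_b\Sigma.$$
By (5.1), $\lambda=c$. So $h=\mathcal L_Yg$ and $k=\mathcal L_Y\Sigma$.

The identity $\operatorname{tr}_{\mathbb T}h=2Y^r\partial_r\log R$ and (5.2) give $|Y|=O(e^{-|r|})$. Also $e^{|r|}|h|\to0$, because $\|h\|_1<\infty$. Hence we may integrate $\langle h,\mathcal L_Yg\rangle$ by parts without boundary terms, and $\operatorname{div}h=0$ gives $h=0$. A $\theta$-independent Killing field has constant coefficients in the coordinates $(r,\theta)$. Its decay forces $Y=0$, and so $k=0$. ∎

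## 6. Proof of the a priori estimates

### 6.1. The gauge, the lapse and the shift.

For a symmetric tensor $u$, let $\langle u\rangle_j$ be the average of $\operatorname{tr}_{\mathbb T}u$ over the $j$-th central torus. Put
$$\mathcal G_bu=(\operatorname{div}u,\langle u\rangle_1,\dots,\langle u\rangle_n).$$
We determine the shift and the curve $b(s)$, with $b(s_0)=s_0\mathbf q$, by requiring
$$\mathcal G_{b(s)}h(s)=\mathcal F(s):=\chi_0(s-s_0)\,\mathcal G_{b(s_0)}h(s_0).\tag{6.1}$$
Here $\chi_0$ is a fixed cutoff with $\chi_0(0)=1$ and $\chi_0=0$ on $[1,\infty)$. We write $db/ds=\mathbf q+\mu$. The existence of this gauge is proved in Section 7.2.

For $A\ge4$ put
$$\eta(s)=Ae^{-2s/5},\qquad\varepsilon(s)=Ae^{-\delta s}.$$
In this section we consider a smooth solution in the gauge (6.1), with data as in Theorem 3.1, that satisfies
$$\frac{\mathcal M_2}{\eta}+\frac{\mathcal M_3}{\varepsilon}\le1,\qquad|b_j-q_js|\le1\qquad\text{on }[s_0,s_1].\tag{6.2}$$
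We assume that $\varepsilon(s_0)$ is small. *The constants $C$ do not depend on $A$, $s_0$ or $s_1$.*

We have $e^{b_j}\eta\le C\varepsilon$, $e^{-s/2}\le\varepsilon\eta$ and $\|\omega\|\le Ce^{-s/3}\le C\varepsilon^2$. Lemma 2.2(a) gives
$$\|h\|_{C^1}+\|k\|_{C^0}\le C\varepsilon.\tag{6.3}$$
The terms that will turn out to be negligible are collected in
$$\mathcal R=\big\|\omega(|h|+|\nabla h|+|k|+|X|+|\nabla X|)\big\|+\sum_je^{-b_j}|\mu_j|+(\varepsilon+A^{-1})\eta.$$

**Lemma 6.1.** *We have*
$$\|\nu\|_{H^2}\le C\big\|\omega(|h|+|\nabla h|+|k|)\big\|+C\varepsilon\eta,\tag{6.4}$$
$$\|X\|_{H^2}+\sum_je^{-b_j}|\mu_j|+\|\partial_sh\|+\|\partial_sk\|\le C\eta,\qquad\|\nu\|_{C^1}+\|X\|_{C^1}+|\mu|\le C\varepsilon.$$

*Proof.* Subtracting the model equation from (2.6) gives
$$\big|(-\Delta_g+3+|\Sigma|_g^2)\nu\big|\le C\omega(|h|+|\nabla h|+|k|)+C|k|^2,$$
up to a collar error $O(e^{-s/2})$. The $L^2$ estimate gives (6.4). The maximum principle and local $W^{2,p}$ estimates give the $C^1$ bound on $\nu$.

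By (2.4),
$$\partial_sh=\mathcal L_Xg-\mu\cdot\partial_bg_b+\Theta,\qquad\Theta=2(N-1)g+2N\Sigma-\mathbf q\cdot\partial_bg_b.$$
By (M2), $\|\Theta\|_{H^1}\le C\eta$ and $\|\Theta\|_{H^2}\le C\varepsilon$. Differentiating (6.1) yields
$$\mathcal G_b(\mathcal L_Xg-\mu\cdot\partial_bg_b)+(\mu\cdot\partial_b\mathcal G_b)h=\partial_s\mathcal F-\mathcal G_b\Theta-(\mathbf q\cdot\partial_b\mathcal G_b)h.\tag{6.5}$$
We measure the unknown $(X,\mu)$ and a right-hand side $(F,c)$ by the respective norms
$$\frac{\|X\|_{H^2}+\sum e^{-b_j}|\mu_j|}{\eta}+\frac{\|X\|_{H^3}}{\varepsilon},\qquad\frac{\|F\|+\sum e^{-b_j}|c_j|}{\eta}+\frac{\|F\|_{H^1}}{\varepsilon}.$$
By Lemma 2.2(a), the right-hand side of (6.5) has norm at most $C$.

For $h=0$, the averaged form of (5.1) shows that the left-hand side is
$$(\operatorname{div}\mathcal L_Xg_b-\mu\cdot\operatorname{div}\partial_bg_b,\ 4\mu).$$
This operator is uniformly invertible, by Lemma 2.2(b) and (M1).

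If $(X,\mu)$ has norm 1, then $\|X\|_{C^1}+|\mu|\le C\varepsilon$ by Lemma 2.2(a). We also have
$$\|\mathcal L_Xh\|_{H^l}\le C\big(\|X\|_{C^1}\|h\|_{H^{l+1}}+\|h\|_{C^1}\|X\|_{H^{l+1}}\big),\qquad l=1,2.$$
So the terms containing $h$ on the left of (6.5) have operator norm $O(\varepsilon)$, and the full operator is uniformly invertible. This bounds $X$ and $\mu$. The bounds on $\partial_sh$ and $\partial_sk$ then follow from (2.4) and (2.5). ∎

### 6.2. Recovering the state from the curvature.

Define $\Psi_b$ from the model by (2.3), and let $\Psi_b^\circ$ be its trace-free part with respect to $g$. Let $\Phi$ be the Weyl field of $\mathbf g$ whose electric and magnetic parts are $\Psi-\Psi_b^\circ$.

We measure spacetime tensors in an orthonormal frame containing $\mathbf n$, at the scale of $g$. Thus the frame components of $\Phi$ and $\mathbf R$ are multiplied by $e^{2s}$, and by a further $e^s$ for each derivative. Then $|\Phi|\simeq|\Psi-\Psi_b^\circ|$, and the Bianchi equations give $|\mathbf D\mathbf R|\le C(|\nabla\Psi|+|\Psi|)$.

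From (6.2), (6.3) and the inequality $\|\nabla u\|_{L^4}^2\le C\|u\|_{C^0}\|\nabla^2u\|$ we get
$$\|\Phi\|\le C\eta,\qquad\|\Psi\|\le C(\eta+\varepsilon^2),\qquad\|\nabla\Psi\|\le C\varepsilon,\qquad\|\Psi\|_{L^4}^2\le C\varepsilon^2.\tag{6.6}$$

**Lemma 6.2.** *We have*
$$\mathcal M_2\le C(\|\Phi\|+\|k\|+\mathcal R),\tag{6.7}$$
$$\mathcal M_3\le C\big(\|\nabla\Psi\|+\eta+(\varepsilon+A^{-1})\varepsilon\big),\tag{6.8}$$
$$\frac d{ds}\|k\|\le-\|k\|+C(\|\Phi\|+\mathcal R).\tag{6.9}$$

*Proof.* Let $\mathcal Z=\|\Phi\|+\|k\|+\mathcal R$, and expand (2.2) and (2.3) about the model. The quadratic terms and the collar errors are $O(\varepsilon\eta)$ in $L^2$. By (6.1), $\|\operatorname{div}h\|_{H^1}\le C\eta/A$. The curvature of $g_b$ is $-1+O(\omega)$, so the formula for $E$ gives
$$\big\|\nabla^*\nabla h-2h+2(\operatorname{tr}h)g_b-\nabla^2\operatorname{tr}h\big\|\le C\mathcal Z.$$
The trace of the tensor on the left is $2(-\Delta+2)\operatorname{tr}h$. Hence $\|\operatorname{tr}h\|_{H^2}\le C\mathcal Z$. The trace-free part $h^\circ$ then satisfies $\|(\nabla^*\nabla-2)h^\circ\|\le C\mathcal Z$. Pairing with $h^\circ$ and using Lemma 2.2(c) gives $\|h^\circ\|\le C\mathcal Z$. Therefore $\|h\|_{H^2}\le C\mathcal Z$.

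The formula for $B$ and the constraints bound $\operatorname{curl}k$, $\operatorname{div}k$ and $\nabla\operatorname{tr}k$ in $L^2$ by $C\mathcal Z$. So $\|k\|_{H^1}\le C\mathcal Z$, which proves (6.7).

For (6.8), use the same elliptic systems with one more derivative. The quadratic terms and the derivatives of $\Psi_b$ are $O(\varepsilon^2)$ in $L^2$. The lower order linear terms are $O(\eta)$, and $\|\operatorname{div}h\|_{H^2}\le C\varepsilon/A$.

Finally, subtract the model equation from (2.5). By (M1) and Lemma 6.1, $\|\partial_sk+k\|\le C(\|\Phi\|+\mathcal R)$. Since $\partial_sg_b=O(\omega)$, this gives (6.9). ∎

Inequality (6.9) is needed because the curvature does not detect flat deformations of the Lorentz cone over $\mathcal H$.

### 6.3. A vector field with the sharp blueshift.

**Lemma 6.3.** *On a double cusp, for every $q'>q$ there are a future timelike vector field and a time function,*
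$$T=\beta_0(r)\,e^s\mathbf n+\beta_1(r)\,\partial_r,\qquad\hat s=s+\beta_2(r),$$
*with $\beta_0-1,\beta_1,\beta_2$ smooth and compactly supported, such that for every future null vector $\xi$,*
$$-\mathbf g(\mathbf D_\xi T,\xi)\le q'\,\Omega\;\xi(\hat s),\qquad\Omega:=-\mathbf g(T,\xi).\tag{6.10}$$

*Proof.* The claim is that $d\log\Omega\le q'\,d\hat s$ along null geodesics. Let $p_0=-\mathbf g(\xi,\partial_t)$, $p_1=\mathbf g(\xi,\partial_x)$ and $v=dx/dt=p_1/p_0$. Then $p_0^2=p_1^2+\Pi^2$, where
$$\Pi^2=e^{2a}R^{-1}(L_1^2e^{-2W}+L_2^2e^{2W})$$
and $L_1,L_2$ are the conserved torus momenta. Hamilton's equations give
$$\frac{dp_0}{dt}=\alpha q(1-v^2)p_0,\qquad\frac{dp_1}{dt}=\big(\alpha\tanh2x+O(e^{-2|x|})\big)(1-v^2)p_0.$$
For $T=F(x)(\partial_t+c(x)\partial_x)$ with $F>0$ and $|c|<1$, it follows that
$$\frac{d\log\Omega}{dt}=\frac{F'}Fv+\frac{\big(\alpha(q-c\tanh2x)+O(|c|e^{-2|x|})\big)(1-v^2)-c'v^2}{1-cv}.\tag{6.11}$$

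Let $\chi$ be smooth and non-decreasing, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. For large $D$ put $\chi_1=\chi(|x|-D)$ and $\chi_2=\chi(|x|-D-1)$. Choose
$$c=\chi_1\tanh\phi,\qquad F=\frac{1-\chi_1}{1+q}+\chi_1e^{-f}\cosh\phi,\qquad d\hat s=\alpha(dt-\chi_2\tanh\phi\,dx).$$
Then $T=e^s\mathbf n$ for $|x|\ge D+1$. By parity we can normalize $\hat s$ so that $\hat s=s$ for $|x|\ge D+2$. We check the three regions with $x\ge0$; the others are symmetric.

- For $x\le D$, (6.11) equals $\alpha q(1-v^2)$, and $d\hat s/dt=\alpha$.
- For $D\le x\le D+1$, again $d\hat s/dt=\alpha$. Up to errors $O(e^{-2D})$ we have $F'=0$, $0\le c\le q$ and $c'\ge0$. So, up to such errors, (6.11) is at most $\alpha(q-c)/(1-c)\le\alpha q$.
- For $x\ge D+1$, (6.11) is $O(e^{-2D})$, and $d\hat s/dt\ge\alpha/2$.

Taking $D$ large proves the lemma. ∎

The exponent $q$ cannot be lowered. At a critical point of $x\mapsto\Pi$ there is a trapped null geodesic, and along it $\Omega\simeq e^{qs}$.

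We fix $q'=q_*+\delta/2$. On the actual spacetime we define $T$ and $\hat s$ on each neck by the formulas of Lemma 6.3, using the actual normal. On the core we put $T=e^s\mathbf n$ and $\hat s=s$.

The frame components of $\mathbf DT$ and $e^s\mathbf D\hat s$ involve only $g,\nabla g,\Sigma,N,\nabla N,X,\nabla X$ and $\mu$. So they differ from those of the model by $O(\varepsilon)$. Where $T=e^s\mathbf n$ we have
$$\mathbf DT=\mathrm{Id}+O(\omega+\varepsilon).\tag{6.12}$$

### 6.4. The Bel–Robinson currents.

**Lemma 6.4.** *We have*
$$\|\mathbf D^a\Phi_{abcd}\|\le C\mathcal R,\qquad\|\mathbf D^a\mathbf D_e\mathbf R_{abcd}\|+\|\mathbf D_{[e}\mathbf D_{f]}\mathbf R\|\le C\varepsilon^2,\tag{6.13}$$
$$\|\nabla\Psi\|\le C(\|\mathbf D_T\mathbf R\|+\|\Psi\|).\tag{6.14}$$

*Proof.* Consider a Weyl field with electric and magnetic parts $\Psi'$. Its divergence is linear in $\Psi'$, $\nabla\Psi'$ and $(\partial_s-\mathcal L_X)\Psi'$, with coefficients depending smoothly on $g,\nabla g,\Sigma,N,\nabla N$ [7, Ch. 7]. The divergence vanishes for $\Psi$. On the model spacetime it also vanishes for $\Psi_b$, away from the collars.

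Comparing with the model, and using (2.4) for $\partial_sg$, we find that on the $j$-th neck
$$|\mathbf D^a\Phi_{abcd}|\le C\omega\big(|h|+|\nabla h|+|k|+|\nu|+|\nabla\nu|+|X|+|\nabla X|+|\mu_j|\big),$$
up to a collar error $O(e^{-s/2})$. On the core the divergence is zero. With (6.4) this gives the first estimate in (6.13). The other two expressions in (6.13) are quadratic in $\mathbf R$, so (6.6) applies.

For (6.14), write $T=\beta_0(e^s\mathbf n+V)$, with $V$ tangent to the leaves and $|V|_g\le\vartheta<1$. Up to $O(|\Psi|)$, the Bianchi equations say that $\operatorname{div}_g\Psi=0$ and that $\mathbf D_{e^s\mathbf n}\mathbf R$ has parts $\pm(\operatorname{curl}_gB,-\operatorname{curl}_gE)$. Up to the same error, $\mathbf D_V\mathbf R$ has parts $\nabla_V\Psi$. By Lemma 2.2(c), the parts of $\beta_0^{-1}\mathbf D_T\mathbf R$ therefore have $L^2$ norm at least $(1-\vartheta-C\varepsilon)\|\nabla\Psi\|-C\|\Psi\|$. ∎

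Let $Q[U,V]$ be the polarized Bel–Robinson tensor, and $Q[U]=Q[U,U]$. It is totally symmetric and trace-free. In terms of Weyl spinors it is a positive multiple of $\operatorname{Re}\,\psi^U_{ABCD}\bar\psi^V_{A'B'C'D'}$. This expression gives three standard facts.

**(Q1)** $Q[U](T_1,T_2,T_3,T_4)\simeq|U|^2$ when the $T_i$ lie in a compact set of future timelike vectors.

**(Q2)** If $U_e$ is a covector with values in Weyl tensors and $\mathbf g^{ea}(U_e)_{abcd}=0$, then $\mathbf g^{ea}Q_{abcd}[U_e,V]=0$ for every $V$. Consequently $|\operatorname{div}Q[U,V]|\le C(|\operatorname{div}U||V|+|U||\operatorname{div}V|)$.

**(Q3)** If $\xi^aU_{abcd}=0$ with $\xi\ne0$ and $U\ne0$, then $\xi$ is null and $Q[U]$ is a positive multiple of $\xi^{\otimes4}$.

We use two currents, indexed by the number $p$ of factors of $T$:

- for $p=3$, $U=\Phi$ and $\mathcal S_{abcd}=Q_{abcd}[\Phi]$;
- for $p=5$, $U=\mathbf D\mathbf R$ and $\mathcal S_{abcdef}=Q_{abcd}[\mathbf D_e\mathbf R,\mathbf D_f\mathbf R]$.

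In both cases the current is
$$\mathcal J^a=-e^{-pq'\hat s}\,\mathcal S^a(T,\dots,T).$$
By (Q1), its flux $\mathcal E_p(s)$ through a leaf satisfies
$$\mathcal E_3\simeq e^{(2-3q')s}\|\Phi\|^2,\qquad\mathcal E_5\simeq e^{(2-5q')s}\|\mathbf D_T\mathbf R\|^2.\tag{6.15}$$

Let $\mathcal K(U)$ be the sum of the terms of $\operatorname{div}\mathcal J$ in which the derivative falls on $T$ or on $\hat s$. It is a quadratic form in $U$. We remove its exponential scale factors and absorb the volume density into it, so that its coefficients are bounded. The divergence theorem, (Q2) and (6.13) then give
$$\frac{d\mathcal E_p}{ds}\le e^{(2-pq')s}\Big(\int_M\mathcal K(U)+C\|U\|\,\mathcal R_p\Big),\qquad\mathcal R_3=\mathcal R,\quad\mathcal R_5=\varepsilon^2.\tag{6.16}$$

The form $\mathcal K$ need not have a sign, but it has two useful properties.

**(K1)** *Outside the supports of $\beta_0-1$ and $\beta_1$ we have $\mathcal K(U)\le C(\omega+\varepsilon)|U|^2$.*

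Indeed, the term coming from $\hat s$ is non-positive by (Q1). The identity in (6.12) contributes nothing, by tracelessness and, when $p=5$, by (Q2).

**(K2)** *On the double cusp, $\mathcal K(U)\le0$ whenever $U$ is annihilated by the principal symbol, at some $\xi\ne0$, of the corresponding first order system in (6.13).*

For $p=3$ the symbol condition is $\xi^aU_{abcd}=0$. For $p=5$ the condition $\xi_{[e}U_{f]}=0$ gives $U=\xi\otimes U'$, and then $\xi^aU'_{abcd}=0$. If $U\ne0$, (Q3) shows in both cases that $\mathcal S$ is a positive multiple of $\xi^{\otimes(p+1)}$ with $\xi$ null. We may take $\xi$ future directed. Then $\mathcal K(U)$ is a positive multiple of
$$\Omega^{p-1}\big(-\mathbf g(\mathbf D_\xi T,\xi)-q'\Omega\,\xi(\hat s)\big),$$
which is non-positive by (6.10).

## 7. Proof of the stability and geometrization theorems

### 7.1. Improving the a priori bound.

We use the following form of the compensated compactness theorem.

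**Theorem** (Tartar [19], Gérard [9]). *Let $u_i\rightharpoonup0$ in $L^2_{\rm loc}$ on an open subset of $\mathbb R^d$, with values in a finite-dimensional real vector space. Let $\mathcal P=\mathcal P^a(x)\partial_a$ have smooth real coefficients, and suppose that $\mathcal Pu_i$ is relatively compact in $H^{-1}_{\rm loc}$. Let $\mathcal K_x$ be a quadratic form, continuous in $x$, such that $\mathcal K_x(u)\le0$ whenever $\mathcal P^a(x)\xi_au=0$ for some real $\xi\ne0$. Then $\limsup\int\psi\,\mathcal K(u_i)\le0$ for every continuous, compactly supported $\psi\ge0$.*

**Proposition 7.1.** *Consider a sequence of solutions as in Section 6, satisfying (6.2) on intervals $[s_0^i,s_i]$, with $A_i\to\infty$ and $\varepsilon(s_0^i)\to0$. Put $\eta_i=\eta(s_i)$ and $\varepsilon_i=\varepsilon(s_i)$. Then*
$$\frac{\mathcal M_2(s_i)}{\eta_i}+\frac{\mathcal M_3(s_i)}{\varepsilon_i}\longrightarrow0.$$

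*Proof.* We may pass to subsequences freely. Use the time $\tau=s-s_i\le0$, and assume that $s_0^i-s_i\to\tau_*\in[-\infty,0]$. If $\tau_*$ is finite, extend $h,k,\nu,X,\mu$ by zero before $s_0^i$.

*Step 1: $\mathcal R(\tau)/\eta_i\to0$ for every $\tau$.* Fix a neck and drop its index. Unwrap it with $y=e^{-b(s_i)}\theta$, and put
$$c_i=e^{b(s_i)}\eta_i\le C\varepsilon_i,\qquad\lambda(\tau)=\int_0^\tau\mu.$$
In the coordinates $(\tau,r,y)$, the metric $e^{-2s_i}\mathbf g$ has the form (2.1). Its spatial metric and shift are
$$dr^2+e^{-2q\tau-2\lambda}\gamma+h,\qquad-q\zeta\partial_r+X-\mu\zeta\partial_r.$$

By (6.2) and Lemma 6.1, the fields $(h,k,\nu,X,\mu,\lambda)/c_i$ have weak limits independent of $y$. The limits satisfy the bound in Theorem 5.1; for $\lambda$ this uses $q<2/5$.

The fields $h/c_i$ and $k/c_i$ are locally uniformly Lipschitz in $\tau$ with values in $L^2_{\rm loc}$, apart from a jump of size $O(1/A_i)$ at $s_0^i$. So they converge for every $\tau$, weakly in $H^2_{\rm loc}\times H^1_{\rm loc}$, to limits that are continuous in $\tau$.

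Expand (2.2)–(2.6) about the double cusp and divide by $c_i$. By (6.3) and Lemma 6.1, the nonlinear terms are $O(\varepsilon_i)$ in $L^2_{\rm loc}$. Hence the limit solves the linearized equations. Adding the pure gauge solution $\mathcal L_{\lambda\zeta\partial_r}\mathbf g$ cancels the term $-\mu\zeta\partial_r$ in the shift and puts the limit in the form required by Theorem 5.1. The gauge conditions of that theorem hold as well, because the normalized source in (6.1) is $O(1/A_i)$. We conclude that the limits of $h/c_i$ and $k/c_i$ vanish for all $\tau\le0$.

Now fix $\tau$. By (M3) and (6.4),
$$\big\|\omega(|h|+|\nabla h|+|k|)\big\|+\|\nu\|_{H^2}=o(\eta_i).$$
Passing to the limit in (6.5), any weak limit $(X_\infty,\mu_\infty)$ of $(X,\mu)/c_i$ at this time satisfies
$$\mathcal G(\mathcal L_{X_\infty}g-\mu_\infty\partial_bg)=0.$$
By (5.1), $\mu_\infty=0$. Integration by parts then shows that $X_\infty$ is a Killing field with $\|X_\infty\|_2<\infty$, so it vanishes. Another use of (M3) gives $\mathcal R(\tau)/\eta_i\to0$. The convergence is bounded on bounded intervals, by Lemma 6.1.

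*Step 2: the curvature.* Let $u_i=\Phi/\eta_i$ for $p=3$, and $u_i=\mathbf D\mathbf R/\varepsilon_i$ for $p=5$. By (6.6), these are bounded in $L^2(M)$ on bounded $\tau$-intervals. We claim that, for every bounded interval $I$,
$$\limsup_{i\to\infty}\int_I\int_Me^{(2-pq')\tau}\,\mathcal K(u_i)\le0,\tag{7.1}$$
where only times after $s_0^i$ are included.

Unwrap a neck as in Step 1. Take components in the frame formed by the normal and by the Gram–Schmidt orthonormalization, for $g$, of the model frame. We check the hypotheses of the compensated compactness theorem for the unwrapped fields $e^{-b(s_i)}u_i$.

They converge weakly to zero. For $p=3$ this follows from Step 1, because $\Phi$ is linear in $(h,k)$ up to an error $O(\varepsilon\eta)$. For $p=5$ it follows from $\|\Psi\|/\varepsilon_i\to0$.

They satisfy the first order systems in (6.13), with sources and connection coefficients that contribute terms bounded in $L^2_{\rm loc}$. Multiply these systems by $N$. The coefficients of $\partial_\tau$ are then constant. The coefficients of the spatial derivatives converge uniformly, together with their first spatial derivatives, to those of the double cusp. So the principal part $\mathcal P$ of the system on the double cusp maps our sequence to a relatively compact subset of $H^{-1}_{\rm loc}$.

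The coefficients of $\mathcal K$ converge uniformly to those of the double cusp, and there (K2) gives the sign condition.

Apply the theorem with a product of cutoffs in $\tau$, $r$ and $y$. The integrand is periodic in $y$ with periods tending to zero. Thus integration against a cutoff in $y$ of integral 1 is asymptotic to averaging over the torus. The cutoff in $\tau$ can be removed, since $\|u_i(\tau)\|$ is bounded. Take the cutoff in $r$ equal to 1 on $|r|\le D$. By (K1), the rest of $M$ contributes at most $Ce^{-D}+o(1)$. Letting $D\to\infty$ proves (7.1).

Normalize the fluxes by
$$\widetilde{\mathcal E}_3=\frac{e^{-(2-3q')s_i}}{\eta_i^2}\,\mathcal E_3,\qquad\widetilde{\mathcal E}_5=\frac{e^{-(2-5q')s_i}}{\varepsilon_i^2}\,\mathcal E_5.$$
By (6.16), (7.1) and Step 1,
$$\widetilde{\mathcal E}_p(\tau)\le\widetilde{\mathcal E}_p(\tau_1)+o(1)\qquad\text{for }\tau_1\le\tau\le0.$$

If $\tau_*$ is finite, we start from $s_0^i$. There the hypothesis on the data gives $\widetilde{\mathcal E}_p=O(A_i^{-2})$.

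If $\tau_*=-\infty$, then (6.6) and (6.15) give
$$\widetilde{\mathcal E}_3(\tau_1)\le Ce^{(2-3q'-4/5)\tau_1}=Ce^{3\delta\tau_1/2},\qquad\widetilde{\mathcal E}_5(\tau_1)\le Ce^{(2-5q'-2\delta)\tau_1}=Ce^{\delta\tau_1/2}.$$
Both tend to zero as $\tau_1\to-\infty$. This is the essential use of (2.9).

In either case we obtain, for every $\tau$,
$$\|\Phi(\tau)\|=o(\eta_i),\qquad\|\mathbf D_T\mathbf R(\tau)\|=o(\varepsilon_i).\tag{7.2}$$

*Step 3: the state.* By (6.9), Step 1, (7.2) and dominated convergence,
$$\|k(0)\|\le e^{\tau_1}\|k(\tau_1)\|+o(\eta_i).$$
If $\tau_*$ is finite, we start from $s_0^i$, and the first term is $O(\eta_i/A_i)$. Otherwise it is at most $e^{3\tau_1/5}\eta_i$, and we let $\tau_1\to-\infty$. Hence $\|k(0)\|=o(\eta_i)$, and (6.7) gives $\mathcal M_2(s_i)=o(\eta_i)$.

Since $\eta_i/\varepsilon_i\to0$, the estimates (6.8), (6.14), (6.6) and (7.2) give $\mathcal M_3(s_i)=o(\varepsilon_i)$. ∎

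### 7.2. Proof of Theorem 3.1.

*Choice of constants.* There are $A$ and $s_*$ such that, for $s_0\ge s_*$, the bound (6.2) implies
$$\frac{\mathcal M_2}\eta+\frac{\mathcal M_3}\varepsilon\le\frac12\qquad\text{on }[s_0,s_1].$$
Otherwise we could choose counterexamples with $A_i=i$ and $s_0^i\ge i$, contradicting Proposition 7.1. Fix such an $A$. By Lemma 6.1, $|\mu|\le C\varepsilon$. So after increasing $s_*$ we also have $|b_j-q_js|\le1/2$.

*Local existence of the gauge.* A compact vacuum leaf of non-zero constant mean curvature lies in a local CMC foliation, because $-\Delta+|K|^2$ is invertible. Let $(g',\Sigma')(s)$ be the resulting smooth flow with zero shift. We seek diffeomorphisms $\varphi_s$ and parameters $b(s)$ such that
$$\mathcal G_b(\varphi_s^*g'-g_b)=\mathcal F(s).\tag{7.3}$$
At $s_0$ this is solved by $\varphi=\mathrm{id}$ and $b=s_0\mathbf q$. The linearization in $(\varphi,b)$ is the elliptic operator on the left of (6.5), which is invertible whenever (6.2) holds. The implicit function theorem in Hölder spaces and elliptic regularity give a locally unique smooth solution. By the improved bounds, a solution satisfying (6.2) on $[s_0,s_1]$ continues, with (6.2), beyond $s_1$.

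*Global existence.* Suppose that (6.2) holds on $[s_0,s_1)$ with $s_1<\infty$. The breakdown criterion of Klainerman and Rodnianski [11] concerns vacuum CMC foliations by compact leaves of negative Yamabe type. It says that the spacetime and the foliation extend past a non-zero value of the mean curvature as long as $\|K\|_{C^0}+\|\nabla\log N\|_{C^0}$ stays bounded. Here $\sigma(M)<0$, and the bound follows from (6.3) and Lemma 6.1. So $g'$ is smooth past $s_1$.

The metrics $\varphi_s^*g'$ are uniformly positive and bounded in $H^3\subset C^{1,1/2}$. The transformation law of the Christoffel symbols then bounds $\varphi_s$ and its inverse in $C^{2,1/2}$. Since $X$ and $\mu$ are bounded, $(\varphi_s,b(s))$ converges in $C^{2,1/4}\times\mathbb R^n$ as $s\to s_1$. The limit solves (7.3), so it is smooth. It satisfies (6.2) by lower semicontinuity. The implicit function theorem applies at $s_1$, and the solution continues.

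Thus (6.2) holds for all $s\ge s_0$. The estimates of the theorem follow from (6.2), (6.3) and Lemma 6.1, with $b_\infty=\int_{s_0}^\infty\mu\,ds$.

*Completeness.* Let $\xi$ be the velocity of a future inextendible geodesic, either null or unit timelike, and put $\mathsf e=-\mathbf g(\mathbf n,\xi)$. Then $\mathsf e\simeq e^{-\hat s}\Omega$.

On the actual spacetime, (6.10) holds for null vectors with $q'+C\varepsilon<1/2$ in place of $q'$. Both sides are quadratic in $\xi$ with bounded coefficients. So the inequality also holds, with constant 1, for unit timelike vectors with $\mathsf e$ large. Hence $e^{-\hat s}\Omega$ is non-increasing whenever it is large, and $\mathsf e$ is bounded.

It follows that $\xi(e^s)=\mathsf e/N$ is bounded. The leaves are compact, so $s\to\infty$ along the geodesic. Its affine length is therefore infinite. ∎

### 7.3. Proof of Theorem 3.3.

Fix a large $s_0$. Consider the smooth vacuum data whose maximal development contains a Cauchy surface of mean curvature $3e^{-s_0}$ with the following property: in some parametrization by $M$, its state has $\mathcal M_3<e^{-2s_0/5}$ relative to $b=s_0\mathbf q$.

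This set is non-empty by Proposition 3.2. It is open by Cauchy stability and the implicit function theorem for the CMC equation, whose linearization $-\Delta+|K|^2$ is invertible.

Theorem 3.1 applies to these data. The region swept out by the flow is future timelike complete, so it is the whole future of the surface in the maximal development. This proves item 1.

Every compact subset of $\mathcal H$ embeds in $(M,g_b)$ for large $b$, by sending depth $d$ in a cusp to $|r|=b_j-d$. By (2.8), the pulled-back models converge smoothly to $(g_{\mathcal H},0)$. Together with $\mathcal M_3\to0$, this proves item 2. Item 3 follows from the pointwise estimates of Theorem 3.1 and from $b_j=q_js+O(1)$.

The curvature statement in item 4 is contained in (6.6). By (2.8), $\operatorname{Vol}(M,g_b)\to\operatorname{Vol}(\mathcal H,g_{\mathcal H})$, and $\|h\|_{C^0}\to0$ gives the same limit for $g$. This limit equals $(-\sigma(M)/6)^{3/2}$ by [3, §2] or [12, §93]. ∎
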